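\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BC{\mathbb C}\def\BF{\mathbb F}
\def\a{\alpha}\def\e{\varepsilon}\def\s{\sigma}\def\D{\Delta}
\def\pt{\partial}\def\kk{\mathbf k}\def\cL{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title{The colored Jones function to all orders, beyond small angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and L\^e showed that for small complex $\a$ the values
$J_{K,n}(e^{\a/n})$ of the colored Jones polynomials are asymptotic to the
loop expansion. We remove the smallness assumption. For every knot and every
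$\a$ outside a discrete set, these values have a locally uniform asymptotic
expansion to all orders. It is a finite sum of exponentials $e^{nS(\a)/\a}$,
each multiplied by a nonzero series in rational powers of $n$ and powers of
$\log n$. We also characterize the largest domain around $0$ on which the loop
expansion itself is valid. The main tools are a linear recursion in the level
and a monodromy theorem for that recursion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The loop expansion for small angles}
Let $J_{K,n}(q)\in\BZ[q^{\pm1}]$ be the Jones polynomial of a knot $K$ colored
by the $n$-dimensional representation of $\mathfrak{sl}_2$, with value $1$ on
the unknot. Let $\D_K$ be the symmetric Alexander polynomial, with
$\D_K(1)=1$. By \cite{BG,Ro} there are Laurent polynomials $P_{K,k}$, with
$P_{K,0}=1$, such that
\begin{equation}\label{eq.loop}
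J_{K,n}(e^{\a/n})\sim\sum_{k\ge0}R_k(\a)\Big(\frac{\a}{n}\Big)^k,
\qquad R_k(\a)=\frac{P_{K,k}(e^\a)}{\D_K(e^\a)^{2k+1}},
\end{equation}
in the sense of formal power series in $\a$. Garoufalidis and L\^e
\cite{GL2,GL3} proved that \eqref{eq.loop} is an actual asymptotic expansion,
as $n\to\infty$, when the \emph{angle} $\a$ lies in some neighborhood of $0$.

This leaves two questions. How far does \eqref{eq.loop} remain valid, and what
replaces it farther out? Answers are available for particular knots, such as
torus knots \cite{M1} and the figure-eight knot. For the latter, see
\cite{M2} and the recent papers of Murakami \cite{M3} and Hock--Shadrin
\cite{HS}. We treat both questions for all knots.

\subsection{Asymptotics to all orders}
Recall from \cite{GL1} that there is a recursion
\begin{equation}\label{eq.rec}
\sum_i A_i(q^n,q)\,J_{K,n+i}(q)=0
\end{equation}
with polynomial coefficients $A_i(X,q)$, not all divisible by $q-1$.

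\begin{theorem}\label{thm.1}
For every knot $K$ there is a closed discrete set $E_K\subset\BC$ such that
each point of $\BC\setminus E_K$ has a neighborhood $U$ on which, for large $n$,
\begin{equation}\label{eq.main}
J_{K,n}(e^{\a/n})=\sum_{j}e^{nS_j(\a)/\a}f_{j,n}(\a),\qquad
f_{j,n}(\a)\sim\sum_{k\ge k_0}\sum_{l=0}^{l_0}
a_{j,k,l}(\a)\,n^{-k/\mu}(\log n)^l .
\end{equation}
Here the sum over $j$ is finite and nonempty, and $k_0$, $l_0\ge0$ and
$\mu\ge1$ are integers. All the functions are holomorphic on $U$, and the
$e^{S_j/\a}$ are distinct. Each asymptotic expansion is uniform on $U$ and is
not identically zero. Moreover, $L=e^{S_j'(\a)}$ is a root of
$\sum_iA_i(e^\a,1)L^i$.
\end{theorem}

The theorem covers the imaginary axis, away from $E_K$, and the curves along
which the dominant exponential changes. It excludes factors of intermediate
growth such as $e^{c\sqrt n}$, as well as irrational powers of $n$.

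Let $\Omega_K$ be the component containing $0$ of the interior of the set
$$
\{\a\in\BC : \limsup_n \tfrac1n\log|J_{K,n}(e^{\a/n})|\le0\}.
$$
Any domain containing $0$ on which \eqref{eq.loop} holds lies in $\Omega_K$.
The next theorem says that exponential growth is the only obstruction.

\begin{theorem}\label{thm.2}
{\rm(a)} The function $\D_K(e^\a)$ has no zero in $\Omega_K$, and
\eqref{eq.loop} holds to all orders, uniformly on compact subsets of $\Omega_K$.
\newline
{\rm(b)} In a neighborhood $U$ as in Theorem \ref{thm.1}, the boundary of
$\Omega_K$ lies on the curves $\Re(S_j(\a)/\a)=0$ for which $S_j/\a$ is not
constant.
\end{theorem}

\subsection{A comparison with physics}
Complex Chern--Simons theory predicts expansions of the shape \eqref{eq.main},
with one term for each contributing flat connection \cite{Gu,DGLZ}.
Theorem \ref{thm.1} establishes this shape with no hypothesis on the knot. The
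proof exhibits each $S_j$ as a limit of critical values of a sum of
dilogarithms (Remark \ref{rem.S}).

We do not prove that such a limit always comes from a representation of the
knot group, and we do not decide which $S_j$ occur. We obtain no expansion at
the points of $E_K$, which may include $2\pi i$. In particular, the volume
conjecture does not follow.

\subsection{WKB}
Garoufalidis and Geronimo \cite{GG} developed WKB analysis for equations like
\eqref{eq.rec}, assuming that the eigenvalues neither collide nor vanish. Away
from $\a=0$, such an equation determines its WKB solutions only up to functions
of $q$. We control these functions by a second recursion, in the \emph{level}
$w=2\pi i/\log q$. It is modeled on the quantum modular cocycles of
Garoufalidis--Zagier \cite{GZ} and Garoufalidis--Wheeler \cite{GW}. The latter
authors proved modularity in several examples, and expect it for all proper
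$q$-hypergeometric sums.

\subsection{The main ideas}
Section \ref{sec.proof1} deduces Theorem \ref{thm.1} from a statement about the
two recursions, Theorem \ref{thm.3}. In Section \ref{sec.level} we deform the
state sum generically, construct the recursion in the level from Faddeev's
quantum dilogarithm, and solve the deformed system by formal Gaussian integrals.

When the deformation is removed, critical points may collide or escape to
infinity. Section \ref{sec.mono} deals with this by treating two of the shift
operators as coordinates. The system then becomes a regular connection on a
formal surface. This device is borrowed from microlocal analysis \cite{KK}.

Theorem \ref{thm.2}(a) is independent of the rest. It comes from optimal
truncation and the two-constants theorem.

\section{Two formulas for the colored Jones function}

Throughout, $C$ denotes a positive constant whose value may change, and
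$$
e(z)=e^{2\pi iz},\qquad \tau=1/w,\qquad q=e(\tau),\qquad x=n\tau=\a/2\pi i .
$$
We write $J(n,w)=J_{K,n}(q)$. The operators $\s_n$ and $\s_w$ add $1$ to $n$
and to $w$. They send $(x,\tau)$ to $(x+\tau,\tau)$ and to $(x,\tau)/(1+\tau)$.

\subsection{The state sum}
The $R$-matrix formula \cite[Sec.~3]{GL1} has the form
\begin{equation}\label{eq.state}
J_{K,n}(q)=\sum_{k\in\BZ^d}(-1)^{\ell_0(n,k)}q^{Q(n,k)}
\prod_{j\ge1}(q;q)_{\ell_j(n,k)}^{\e_j}.
\end{equation}
Here $\e_j=\pm1$, the $\ell_j$ are finitely many integral affine forms, and $Q$
is a rational quadratic polynomial. The sum is over the $k$ with
$\ell_j(n,k)\ge0$ for all $j\ge1$, and these satisfy $0\le k_i\le n$. Note that
any inequality $\ell\ge0$ can be recorded by inserting a quotient
$(q;q)_\ell/(q;q)_\ell$.

\subsection{The cyclotomic expansion}
Habiro's formula \cite{Ha} reads
\begin{equation}\label{eq.cyc}
J_{K,n}(e^{\a/n})=\sum_{k\ge0}h_k(\a,\a/n),\qquad
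h_k(\a,y)=C_{K,k}(e^y)\prod_{j=1}^k(e^\a+e^{-\a}-e^{jy}-e^{-jy}).
\end{equation}
Here $h_0=1$, and the terms with $k\ge n$ vanish. By \cite{GL3}, the Laurent
polynomial $C_{K,k}$ has $l^1$-norm at most $C^k$ and exponents in
$[-Ck^2,Ck^2]$. Hence, for every closed disk $D$,
\begin{equation}\label{eq.apriori}
e^{-Cn}\le\max_{\a\in D}|J_{K,n}(e^{\a/n})|\le e^{Cn}.
\end{equation}
The lower bound follows from the upper one, the value $J_{K,n}(1)=1$, and the
three circles theorem.

\section{Proof of Theorem \ref{thm.1}}\label{sec.proof1}

This section relies on the following result, which is proved in Sections
\ref{sec.level} and \ref{sec.mono}.

\begin{theorem}\label{thm.3}
For each $R>0$ there is a vector $Y(n,w)$ of shifts of $J$, with first entry
$J$, such that the following hold for all but finitely many $x_0$ with
$0<|x_0|<R$.
\newline
{\rm(a)} For $x$ near $x_0$ and large $n$ we have $\s_nY=M_nY$ and
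$\s_wY=M_wY$, where $\s_w(M_n)M_w=\s_n(M_w)M_n$. The matrices $M_n^{\pm1}$ and
$M_w^{\pm1}$ are holomorphic in $(x,\tau)$ near $(x_0,0)$, apart from poles on
$\tau=0$.
\newline
{\rm(b)} This system has a formal fundamental solution
$\hat H\tau^\Theta e^{wW}$. Here $W=\mathrm{diag}(W_j(x))$ is holomorphic on a
disk $U_0$ around $x_0$, and $\hat H$ is invertible over $\mathcal O(U_0)((\tau))$.
The matrix $\Theta$ is constant, commutes with $W$, and has rational eigenvalues.
\newline
{\rm(c)} The first entry of a nonzero formal solution is nonzero and satisfies
\eqref{eq.rec}.
\newline
{\rm(d)} Put $\beta_j=e^{W_j-xW_j'}$. If $\beta_i(x_0)=\beta_j(x_0)$, then
$\beta_i=\beta_j$.
\end{theorem}

Adding multiples of $2\pi ix$, we arrange that $W_i'=W_j'$ whenever
$e^{W_i'}=e^{W_j'}$. Put
$$
v_0=1/x_0,\qquad D_n(\rho)=\{w:|w-nv_0|\le\rho n\},\qquad\phi=wW(n/w).
$$
Then $\phi/n$ and $\pt_w\phi_j=\log\beta_j$ depend only on $w/n$. We call a
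quantity \emph{flat} if it is $O(n^{-N})$ for every $N$, uniformly in $w$.

By (d) we can fix a small $\e>0$ such that each function
$\psi=\phi_j-\phi_i-2\pi imw$, $m\in\BZ$, is either constant in $w$ or satisfies
\begin{equation}\label{eq.convex}
5\e n\,|\psi''|<|\psi'|\quad\text{on }D_n(5\e).
\end{equation}
If $v_0$ is not real, we also take $\e<|\Im v_0|/2$.

\subsection{A lemma on indefinite summation}

\begin{lemma}\label{lem.sum}
Let $f$ be holomorphic on $D_n(\rho)$, where $4\e\le\rho\le5\e$, with
$|f|\le|e^{\phi_j-\phi_i}|$. Let $0<\eta\le1$. On $D_n(\rho-\eta/n)$ there is a
holomorphic $F$ with $|F|\le Cn\eta^{-2}|e^{\phi_j-\phi_i}|$, such that
$F(w+1)-F(w)=f(w)$ whenever both points lie in this disk.
\end{lemma}

\begin{proof}
Let $\psi_m=\phi_j-\phi_i-2\pi imw$, and let $w_m$ minimize $\Re\psi_m$ on the
smaller disk. Put
$$
I_mf(w)=\int_{w_m}^w f(u)e(m(w-u))\,du,\qquad
F=I_0f-\frac f2+\frac{f'}{12}+\sum_{m\ne0}\frac{I_mf''}{(2\pi im)^2}.
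$$
If $\psi_m$ is not constant, then \eqref{eq.convex} gives
$\Re(1+(w-nv_0)\psi_m''/\psi_m')>0$. So $\psi_m$ maps the disk injectively onto
a convex set. Also, $|\psi_m'|$ varies by a factor at most $e^2$.

The preimage of a segment is therefore a path from $w_m$ to $w$, of length
$O(n)$, along which $\Re\psi_m$ does not decrease. If $\psi_m$ is constant, we
use a straight path. In both cases $I_m$ has norm $O(n)$ for the weight
$|e^{\phi_j-\phi_i}|$, uniformly in $m$. Cauchy's estimates now give the bound
on $F$.

We have $I_mf(w+1)-I_mf(w)=\int_0^1f(w+u)e(-mu)\,du$ and
$\sum_{m\ne0}e(-mu)/(2\pi im)^2=-B_2(u)/2$. So the difference equation is the
Euler--Maclaurin formula on $[w,w+1]$.
\end{proof}

\subsection{Solving the equation in the level}
Truncate $\hat H\tau^\Theta$ at an order that grows slowly with $n$. This gives
a matrix $H(n,w)$, holomorphic on $D_n(5\e)$ and asymptotic to
$\hat H\tau^\Theta$. Write $Y=He^\phi c$. Then
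$$
\s_wc=(1+f)c,\qquad\s_nc=(1+g)c,
$$
where $f$ and $g$ are flat for the submultiplicative norm
$\|f\|=\sup_w|e^\phi fe^{-\phi}|$.

We remove $f$ by Newton's method. Start with $f_0=f$. Solve
$\s_wF_k-F_k=f_k$ by Lemma \ref{lem.sum} with $\eta=2^{-k}$, and put
$f_{k+1}=(1+F_k+f_k)^{-1}f_kF_k$. Then
$$
(1+f_k)(1+F_k)=(1+\s_wF_k)(1+f_{k+1}),\qquad
\|f_{k+1}\|\le Cn4^k\|f_k\|^2.
$$
For large $n$ the product $G=(1+F_0)(1+F_1)\cdots$ converges on $D_n(4\e)$. It
satisfies $\s_wG=(1+f)G$, and $\|G-1\|$ is flat. Replacing $H$ by
$He^\phi Ge^{-\phi}$, we may assume that $f=0$. Now $c$ is $1$-periodic in $w$.
So is $g$, by the compatibility condition in (a).

\subsection{Solving the equation in the color}
Expand $c_j=\sum_mc_{j,m}(n)e(mw)$. For $a=(j,m)$ put $\psi_a=\phi_j+2\pi imw$.
A Fourier coefficient can be computed on any horizontal unit segment, so
\eqref{eq.apriori} gives $|c_ae^{\psi_a}|\le e^{Cn}$ on $D_n(3\e)$. Moving
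vertically by $\e n$, we obtain
$$
|c_ae^{\psi_a}|\le e^{Cn-2\pi\e|m|n}\quad\text{on }D_n(2\e).
$$
Fix a large $B$. The terms outside a certain finite set of indices then add up
to $O(e^{-Bn})$. For $a,b$ in that set, let $\gamma_a$ and $\gamma_{ab}$ be the
maxima of $\Re\psi_a/n$ and $\Re(\psi_a-\psi_b)/n$ on $D_n(\e)$. They do not
depend on $n$, and
$$
\gamma_{ac}\le\gamma_{ab}+\gamma_{bc},\qquad\gamma_a\le\gamma_{ab}+\gamma_b.
$$
Take Fourier coefficients in $\s_nc=(1+g)c$, computing each term at the point
where the relevant maximum is attained. This gives a finite system
$$
c_a(n+1)-c_a(n)=\sum_bg_{ab}(n)c_b(n)+O(e^{-(B+\gamma_a)n}),
$$
in which $e^{\gamma_{ab}n}g_{ab}(n)$ is flat.

We now follow the proof of Levinson's theorem. Let $\mathcal S$ act on the
$(a,b)$ entry of a sequence of matrices by $-\sum_{\nu\ge n}$ if
$\gamma_{ab}\ge0$, and by $\sum_{n_0\le\nu<n}$ otherwise. For large $n_0$, the
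map $X\mapsto1+\mathcal S(gX)$ is a contraction for the norm
$\sup e^{\gamma_{ab}n}|X_{ab}(n)|$. Its fixed point satisfies
$X(n+1)=(1+g(n))X(n)$, and $e^{\gamma_{ab}n}(X-1)_{ab}$ is flat.

The entries of $X^{-1}c$ have increments $O(e^{-(B+\gamma_a)n})$. Hence they
equal $d_a+O(ne^{-(B+\gamma_a)n})$ for some constants $d_a$. Collecting equal
exponents, we find on $D_n(\e)$ that
\begin{equation}\label{eq.Y}
Y=\sum_\psi e^{\psi}\,(Hd_\psi+\text{flat})+O(e^{-(B-1)n}).
\end{equation}
Here $\psi$ runs over some of the $\psi_a$, the $d_\psi$ are nonzero constant
vectors, and each $e^\psi\hat H\tau^\Theta d_\psi$ is a formal solution.

It remains to absorb the last error. For large $B$, the lower bound in
\eqref{eq.apriori} gives an exponent $\psi=\phi_j+2\pi imw$ in \eqref{eq.Y}
with $\Re\psi\ge-Cn$ at some point of $D_n(\e)$, where $C$ is independent of
$B$. A bound of the same kind holds at the center. This is automatic if $v_0$
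is real, and otherwise it follows from $\e<|\Im v_0|/2$. So for large $B$ the
error is flat relative to $e^\psi$, when $x$ is close enough to $x_0$.

The first entry of \eqref{eq.Y} is now \eqref{eq.main}, with $\psi=nS(\a)/\a$.
By (c), each of the series is nonzero and gives a formal solution of
\eqref{eq.rec}. Its leading term yields the equation for $e^{S'(\a)}$. Finally,
the set where the conclusion fails is finite in every disk. \qed

\section{A recursion in the level}\label{sec.level}

\subsection{A generic deformation of the state sum}
Split the range of $k$ in \eqref{eq.state} into residue classes. Then $J$
becomes a finite sum of sums of the same form, in which the sign is independent
of $k$ and the part of $Q$ quadratic in $k$ has integer coefficients. Fix one
of them and drop its sign.

Insert quotients $(q;q)_\ell/(q;q)_\ell$ so that every form occurs in a
denominator. Then insert $2d$ more, for the forms $k_i$ and $n-k_i$, and call
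the denominators of these last quotients \emph{frozen}. Put
$$
G(k)=q^{Q(n,k)+s'\cdot k}\prod_j(q^{1+s_j};q)_{\ell_j(n,k)}^{\e_j},\qquad
F(n,s,w)=\sum_{k\in\BZ^d}G(k).
$$
Here $s_j=0$ for frozen factors, and $s\in\BC^P$ consists of $s'\in\BC^d$ and
the other $s_j$. We use the usual extension of $(u;q)_\ell$ to negative $\ell$,
so the frozen factors make the sum finite.

\begin{lemma}\label{lem.recover}
Given finitely many hyperplanes of $\BQ^P$, the undeformed sum is a
$\BQ$-linear combination of the constant terms at $m=0$ of $F(n,ma,w)$, for
finitely many $a\in\BZ^P$ off these hyperplanes.
\end{lemma}

\begin{proof}
Write $a=(a_+,a_-)$, where $a_-$ corresponds to the denominators that are not
frozen and $a_+$ has no zero entry. The pole at $m=0$ has order at most $P$,
and $1/(q^{1+s_j};q)_\ell$ is holomorphic at $s_j=0$. So the constant term is a
polynomial of degree at most $P$ in $a_-$. Its value at $a_-=0$ is the
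undeformed sum. Choose $a$ generically, and interpolate from the points
$(a_+,ja_-)$ with $1\le j\le P+1$.
\end{proof}

Put $y=s\tau$, $Z_i=q^{k_i}$ and $T_i=q^{s_i'}$. Let $N_0$ be a denominator for
$Q$, and let
$$
\BF_0=\BC\big(e(x/N_0),e(y_1),\dots,e(y_P)\big),\qquad\BF=\BF_0(q^{1/N_0}).
$$
Obtain $G_N$ from $G$ by replacing each $\ell_j$ by $\ell_j-\e_jN$. Then
$G=D_N(Z)G_N$ for a Laurent polynomial $D_N$. Let $\rho_i(Z)$ be the rational
function $G(k+e_i)/G(k)$, where $e_i$ is the $i$th unit vector. The operators
$$
(\s_if)(Z)=\rho_i(Z)f(Z_1,\dots,qZ_i,\dots,Z_d)
$$
commute and act bijectively on $\mathcal M=\bigcup_ND_N^{-1}\BF[Z^{\pm1}]$. Define
\begin{equation}\label{eq.Sigma}
\Sigma(f)=\sum_k(D_Nf)(q^k)\,G_N(k)\qquad(N\gg0).
\end{equation}
The identity $1/(q;q)_\ell=(1-q^{\ell+1})/(q;q)_{\ell+1}$ holds for all
integers $\ell$. Consequently $\Sigma$ is independent of $N$, and
$\Sigma\s_i=\Sigma$. So $\Sigma$ factors through
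$$
\mathcal H=\mathcal M\Big/\sum_i(\s_i-1)\mathcal M .
$$
Integer shifts of $n$ and $s$ multiply $G$ by elements of $\mathcal M$, and they
act semilinearly and bijectively on $\mathcal H$.

\subsection{The quantum dilogarithm}
For small $\tau$ put $b=\sqrt{1+\tau}$, $\delta=b-1/b$ and $q'=\s_wq$. Then
$q=e(b^2)$, $q'=e(-1/b^2)$, $b\delta=\tau$ and $\s_w\tau=\tau-\delta^2$. For
$\Im\tau>0$ let
\begin{equation}\label{eq.g}
g(\eta)=\frac{(qe(b\eta);q)_\infty\,(q';q')_\infty}
{(q'e(\eta/b);q')_\infty\,(q;q)_\infty}
=\frac{\Phi_b(i\eta+i\delta/2)}{\Phi_b(i\delta/2)},
\end{equation}
where $\Phi_b$ is Faddeev's function \cite{Fa}.

We use the following standard facts; see \cite[App.~A]{AK}. The function $g$
extends meromorphically to all $\eta$ and all $b$ near $1$. On the strip
$|\Re\eta|<3/4$, both $g$ and $1/g$ are holomorphic and $O(e^{C|\eta|})$,
uniformly in $b$. Finally,
\begin{equation}\label{eq.gfun}
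g(\eta+b)=\frac{g(\eta)}{1-qe(b\eta)},\qquad
g(\eta-1/b)=(1-q'e(\eta/b))\,g(\eta).
\end{equation}

Let $\mathcal R$ be the ring of germs of holomorphic functions of $(x,y,\tau)$
along the set $|x|\le R$, $y=0$, $\tau=0$.

\begin{proposition}\label{prop.level}
For each $\nu\in\BZ^d$ there are $N$ and
$p_\nu\in D_N^{-1}\mathcal R[Z^{\pm1}]$ such that
$\s_w\Sigma(Z^\nu)=\Sigma(p_\nu)$.
\end{proposition}

\begin{proof}
Absorb $\nu\cdot k$ and $s'\cdot k$ into $Q$. Regard $z=\delta k$ as a complex
variable, so that $Z_i=e(bz_i)$. Let $\mathcal O_h$ consist of the functions
which are holomorphic for $|\Re z_i|<h$ and for $(x,y,\tau)$ near the above
set, and which are $O(e^{C|z|})$ there. Put
$\mathcal F_h=\bigcup_ND_N^{-1}\mathcal O_h$.

Let $\theta_i$ be the shift of $z_i$ by $1/b$. Let $\s_i$ be $\rho_i$ times the
shift by $\delta$. Put $\theta_i'=\theta_i\s_i$, which is $\rho_i$ times the
shift by $b$. These operators commute, and each decreases $h$ by at most $2$.
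We use a bounded number of them, so we take $h$ large and omit it from the
notation.

Formula \eqref{eq.Sigma} extends to $\mathcal F$, by evaluation at $z=\delta k$,
and it remains $\s_i$-invariant. By the growth condition, the elements of
$\mathcal F$ fixed by all $\theta_i$ are those of
$\bigcup_ND_N^{-1}\mathcal R[Z^{\pm1}]$.

\emph{Step 1: the ratio $\s_wG/G$.} Define
$$
\omega=e(-\delta^2Q)\prod_j
\bigg(\frac{g(\delta s_j+\delta\ell_j)}{g(\delta s_j)}\bigg)^{\e_j}.
$$
Since $\delta n=x/b$ and $\delta s=y/b$, this is meromorphic in $(z,x,y,\tau)$,
also at $\tau=0$. By \eqref{eq.gfun}, multiplication by $D_N$ replaces the
argument $\delta s_j+\delta\ell_j$ by $\delta s_j+\delta\ell_j-\e_jNb$. For
large $N$ the result has no poles in the strip. The Gaussian factor is
$O(e^{C|z|})$ there, because $Q$ is real. Hence $\omega\in\mathcal F$.

The first equation in \eqref{eq.gfun}, and the integrality of the coefficient
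of $k_i^2$ in $Q$, give $\theta'_i\omega=\omega$. The two equations together give
$$
\frac{g(\delta s_j+\delta\ell-\e_jNb)}{g(\delta s_j)}
=\frac{(q'^{\,1+s_j};q')_\ell}{(q^{1+s_j};q)_{\ell-\e_jN}}\qquad(\ell\in\BZ).
$$
For a frozen factor, the reciprocal of this identity holds for $\ell\ge-N$, and
its two sides vanish when $\ell<0$. Therefore $\Sigma(\omega)=\s_w\Sigma(1)$.

\emph{Step 2: inverting $\theta_i-1$.} Let $f\in\mathcal O_h$, and suppress the
variables other than $z=z_i$. For large $M$ and $|c|\le1/4$ put
$$
\tilde f(z)=\int_{c-i\infty}^{c+i\infty}
\Big(\frac{\cos\pi bz}{\cos\pi b\eta}\Big)^{2M}
\frac{b\,f(\eta)\,d\eta}{e(b(\eta-z))-1},\qquad c<\Re z<c+\Re(1/b).
$$
These integrals agree on overlaps. Comparing $c=1/4$ with $c=-1/4$ by the
residue theorem gives $\tilde f(z+1/b)-\tilde f(z)=f(z)$. This equation extends
$\tilde f$ to an element of $\mathcal O_h$. The construction preserves
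periodicity in the other variables, and $D_N$ is periodic. By the usual
induction on the variables, the Koszul complex of the $\theta_i-1$ on
$\mathcal F$ is exact in positive degrees.

\emph{Step 3: exchanging the periods.} Adjoin anticommuting variables
$u_i,u_i'$ to $\mathcal F$, and put
$$
\mathsf d=\sum_i(\theta_i-1)u_i,\qquad\mathsf d'=\sum_i(\theta'_i-1)u'_i.
$$
Both differentials kill $\omega_0=\omega\,u_1\cdots u_d$. For $j<d$, use Step 2
to write $\omega_j=\mathsf d\eta_j$, and put $\omega_{j+1}=-\mathsf d'\eta_j$.
This is again killed by both. Thus $\omega_d=(-1)^dp\,u_1'\cdots u_d'$ with $p$
fixed by all $\theta_i$, and
$$
\omega_0-\omega_d=(\mathsf d+\mathsf d')\sum_j\eta_j.
$$
Now substitute $u_i'=-u_i$. Since $\theta_i-\theta_i'=(1-\s_i)\theta_i$, we get
\begin{equation}\label{eq.tele}
\omega-p\in\sum_i(\s_i-1)\mathcal F .
\end{equation}
Applying $\Sigma$ finishes the proof.
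\end{proof}

\subsection{Counting critical points}
Let $L_j$ be the part of $\ell_j$ linear in $k$. At $q=1$, the function
$\rho_i$ is $T_i$ times a monomial times
$\prod_j(1-c_jZ^{L_j})^{\e_jL_j(e_i)}$, with $c_j\in\BF_0$. A \emph{critical
point} is a point of the torus over $\overline{\BF}_0$ at which no factor
$1-c_jZ^{L_j}$ vanishes and $\rho_1=\dots=\rho_d=1$.

The $T_i$ are independent variables, so the critical points form the generic
fiber of a map between varieties of dimension $d$. They are therefore finite in
number and nondegenerate. Let $r$ be their number. The next count is in the
spirit of Aomoto and Kato \cite{Ao}.

\begin{lemma}\label{lem.dim}
We have $\dim_\BF\mathcal H\le r$.
\end{lemma}

\begin{proof}
We first prove finiteness, as in \cite{WZ}. Let $f_1,\dots,f_M$ have the form
$Z^\nu/D_N$. The functions $T^{-\kappa}\s^\kappa f_j$, for $\kappa\in\BZ^d$ with
$|\kappa|\le h$, do not involve $T$. For large $h$ they lie in a space of
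dimension at most $Ch^d$, where $C$ is independent of the $f_j$. If $M$ is
large, they satisfy a linear relation with coefficients free of $T$. This gives
a nontrivial relation among the $f_j$ in $\mathcal H$.

So $\mathcal H$ is finite dimensional. For some $N$ it is generated by
$v=1/D_N$ under the shifts of the $s_i'$, which we denote by $Z_i$. Comparing
$G_N(k+\kappa)$ with $G_N(k)$ gives a relation $P^+_\kappa(Z)v=P^-_\kappa(Z)v$
for each $\kappa\in\BZ^d$. Up to powers of $q$ in the individual factors,
$$
P_\kappa^+=T^\kappa\cdot\text{monomial}\cdot
\prod_{\e_jL_j(\kappa)>0}(1-c_jZ^{L_j})^{|L_j(\kappa)|},\qquad
P_\kappa^-=\prod_{\e_jL_j(\kappa)<0}(1-c_jZ^{L_j})^{|L_j(\kappa)|}.
$$

Extend scalars to $\BF_0((\tau^{1/\mu}))$ for a suitable $\mu$. We apply the
slope decomposition of difference modules \cite[Ch.~14]{Ke} to the commuting
operators $Z_i$. It splits $\mathcal H$ into summands such that on each one,
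for some $a\in\BQ^d$, the operators $\tau^{-a_i}Z_i$ are automorphisms of a
lattice. We may take the lattice generated by the projection of $v$. Its
reduction is a nonzero cyclic module over a commutative ring of Laurent
polynomials. It is killed by the initial forms, for the weight $a$, of all the
$P_\kappa^+-P_\kappa^-$.

Let $Z_0$ be a common zero of these initial forms. Let $I$ be the set of $j$
with $L_j(a)=0$ and $c_jZ_0^{L_j}=1$, and let
$\Lambda=\bigcap_{j\in I}\ker L_j\subset\BZ^d$. For $\kappa\in\Lambda$, the
initial forms of $P_\kappa^\pm$ do not vanish at $Z_0$. They must then have the
same weight and the same value. Thus $T^\kappa$ is the value at $Z_0$ of a
rational function which is free of $T$ and homogeneous of weight $0$.

Now $Z_0$ lies on a coset, also free of $T$, of the torus with cocharacter
lattice $\Lambda$, and $a\in\Lambda\otimes\BQ$. If $a\ne0$, the $T^\kappa$ with
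$\kappa\in\Lambda$ would have transcendence degree less than the rank of
$\Lambda$ over the remaining variables. This is absurd, so $a=0$.

The $L_j$ with $j\in I$ are linearly independent. Indeed, a relation among them
gives a multiplicative relation among the $c_j$. But a factor which is not
frozen has its own variable $e(y_j)$, and the two frozen factors for $k_i$ and
$n-k_i$ cannot vanish together.

If $I$ were nonempty, we could choose $\kappa$ with $\e_jL_j(\kappa)>0$ for all
$j\in I$. Then $P_\kappa^+(Z_0)=0\ne P_\kappa^-(Z_0)$, a contradiction. So the
reduction of the lattice is a quotient of the coordinate ring of the critical
points.
\end{proof}

\subsection{Formal solutions}
We now restrict to a line $s=ma$ with $a\in\BZ^P$. Put $t=m\tau$, and let
$\s_m$ add $1$ to $m$. If $r=0$ then $F=0$, so assume that $r>0$. Choose
monomials $Z^{\nu_1}=1,\dots,Z^{\nu_r}$ which form a basis of the functions on
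the set of critical points.

\begin{proposition}\label{prop.generic}
Let $a$ avoid finitely many hyperplanes. Then the vector $(\Sigma(Z^{\nu_i}))_i$
satisfies a compatible linear system for $\s_n,\s_m,\s_w$. The coefficients are
meromorphic in $(x,t,\tau)$ along $|x|\le R$, $t=\tau=0$, and the following hold.
\newline
{\rm(a)} The matrix of $\s_m$ is rational in $e(x/N_0)$, $e(t)$ and $e(\tau/N_0)$.
\newline
{\rm(b)} At generic $(x,t)$ there is a formal fundamental solution
$\hat A\,\tau^{\kappa}\,\mathrm{diag}(e^{wW_c(x,t)})$, where $c$ runs over the
critical points and $\kappa\in\frac12\BZ$. The matrix $\hat A$ is a power
series in $\tau$ with invertible constant term. Its coefficients lie in a
finite extension of $\BC(e(x),e(t))$.

In particular, the three matrices and their inverses have no pole along $\tau=0$.
\end{proposition}

\begin{proof}
At first we keep all the parameters $s$. The asymptotic series of
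$(qe(u);q)_\infty$ and of $(q;q)_\infty$ are
$$
\Psi(u)=\exp\sum_{j\ge0}\frac{B_j(1)}{j!}(2\pi i\tau)^{j-1}\Li_{2-j}(e(u)),
\qquad\Psi(0):=(-i\tau)^{-1/2}e\Big(-\frac{w+\tau}{24}\Big).
$$
Obtain $\hat G$ from $G$ by replacing $(q^{1+s_j};q)_{\ell_j}$ by
$\Psi(y_j)/\Psi(y_j+\tau\ell_j)$. Under shifts of $n$, $s$ and $k$ it has the
same ratios as $G$.

Moreover, $\s_w\hat G/\hat G$ is the Taylor series of $\omega$. It suffices to
check this factor by factor. For $\Im u>0$ it follows from \eqref{eq.g}, by
letting $\tau\to0$ along the positive imaginary axis. For other $u\notin\BZ$ it
follows by analytic continuation.

In the variable $u=\tau k$, the leading exponent of $\hat G$ is $w$ times
\begin{equation}\label{eq.pot}
2\pi i\big(Q_2(x,u)+y'\cdot u\big)+\frac1{2\pi i}\sum_j\e_j
\Big(\Li_2(e(y_j))-\Li_2\big(e(y_j+\ell_j^0(x,u))\big)\Big).
\end{equation}
Here $Q_2$ and $\ell_j^0$ are the homogeneous parts of degrees $2$ and $1$, and
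$y'=s'\tau$. Lift a critical point $c$ to a point with $|\Re u_i|\le1/2$. The
gradient of \eqref{eq.pot} there is $2\pi i\lambda$ for some $\lambda\in\BZ^d$,
and the Hessian is nondegenerate. As in \cite{DGLZ}, let
$$
I_c(f)=\int f\,\hat G\,e(-\lambda\cdot k)\,dk
$$
be the stationary phase series at that point.

Stationary phase is compatible with changes of variables and with substitutions
in the parameters. So $I_c$ kills $(\s_i-1)\mathcal F$, commutes with the
shifts of $n$ and $s$, and satisfies $\s_wI_c(1)=I_c(\omega)$. By
\eqref{eq.tele}, it follows that $\s_wI_c(Z^\nu)=I_c(p_\nu)$.

The leading term of $I_c(Z^\nu)/I_c(1)$ is $c^\nu$. Hence the $Z^{\nu_i}$ are
independent in $\mathcal H$, and by Lemma \ref{lem.dim} they are a basis.
Express their shifts, and the $p_{\nu_i}$, in this basis. We get a system
satisfied by $\Sigma$ and by every $I_c$. The matrix $(I_c(Z^{\nu_i}))$ has the
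form stated in (b). Since it is invertible, the system is compatible and its
matrices are invertible.

To restrict to $s=ma$, we need finitely many Laurent polynomials, and their
$q$-shifts, to stay nonzero. These are the denominators of the system, and the
polynomials which control the critical points and $\det(c^{\nu_i})$. It
suffices that $a$ give different exponents to the different monomials in $e(y)$
that occur in them.
\end{proof}

\section{Proof of Theorem \ref{thm.3}}\label{sec.mono}

We have to pass from generic $t$ to $m=0$. Let $\kk$ be an algebraic closure of
the field of meromorphic functions on the disk $|x|\le R$.

\subsection{A lemma on connections}
The next lemma is a formal version of two known facts. One is Deligne's theorem
on restrictions of regular connections, which Andr\'e proved algebraically
\cite{An}. The other is Kashiwara's theorem on quasi-unipotence \cite{Ka}.

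\begin{lemma}\label{lem.surface}
Let $F\in\kk[[\xi,\zeta]]$ be reduced and divisible by $\xi$. Consider a flat
connection on a finitely generated $\kk[[\xi,\zeta]][1/F]$-module which is
regular, with rational exponents, along each branch of $F=0$. Let $\Lambda$ be
a lattice at the prime $(\xi)$, stable under $\xi\pt_\xi$ and $\pt_\zeta$. Then
the connection $\Lambda/\xi\Lambda$ over $\kk((\zeta))$ is regular, with
rational exponents.
\end{lemma}

\begin{proof}
Blow up, at least once, until $\operatorname{div}F=\sum m_EE$ has simple normal
crossings. A choice of lattices at the generic points of the components defines
a reflexive, hence locally free, extension of the module.

Let $\rho_E$ be the Poincar\'e--Katz rank along $E=\{u=0\}$. We use two
consequences of the Turrittin--Levelt decomposition \cite[\S2]{An}.
\begin{itemize}
\item For rational $c\ge\rho_E$ there is, after ramification, a lattice stable
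under $u^c\nabla_\theta$ for all logarithmic vector fields $\theta$. For $c=0$
no ramification is needed.
\item If $c>0$, the characteristic polynomial of the reduction of
$u^c\nabla_{u\pt_u}$ is independent of that lattice. The reduction is nilpotent
exactly when $c>\rho_E$.
\end{itemize}

Suppose that $c=\max\rho_E/m_E$ is positive. It is then attained on an
exceptional curve $E$. Near each point of $E$, after ramification, there is a
free lattice stable under the $F^c\nabla_\theta$. Raise the eigenvalues of
$F^c\nabla_{u\pt_u}$ on $E$ to a power which clears the denominator of $c$.
Their symmetric functions are independent of the choices, and regular at every
point of $E\cong\mathbb P^1$. So they are constant, and they are not all zero.

Thus the operator is not nilpotent at a crossing $E\cap E'$, which forces
$\rho_{E'}=cm_{E'}$. By connectedness we reach a branch of $F=0$, a
contradiction. So every $\rho_E$ vanishes. The module therefore extends to a
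bundle with a logarithmic connection, and we choose the extension to agree with
$\Lambda$.

Let $\kappa$ be an eigenvalue of the residue along an exceptional curve $E$,
and let $\mathcal E$ be its generalized eigenbundle on $E$. Then
$\nabla-(\kappa/m_E)\,dF/F$ induces a logarithmic connection on
$\det\mathcal E$. The residue theorem gives
$$
\sum_{E'}\ \sum_{\kappa'}m_{E'}\Big(\frac{\kappa'}{m_{E'}}-\frac{\kappa}{m_E}\Big)\in\BZ .
$$
Here $E'$ runs over the neighbors of $E$, and $\kappa'$ over the eigenvalues of
the residue along $E'$ on the fiber of $\mathcal E$.

If some exponent is irrational, choose a $\BQ$-linear map $l:\kk\to\BQ$ which
kills $1$ and is positive on that exponent. Choose $(E,\kappa)$ maximizing
$l(\kappa)/m_E$. By the displayed formula, every neighbor of $E$ attains the
maximum too. Again we reach a branch of $F=0$, a contradiction.

Finally, where the strict transform of $\xi=0$ meets the exceptional divisor,
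there are coordinates $\zeta$ and $\xi/\zeta^j$. The residues of
$\zeta\pt_\zeta+j\xi\pt_\xi$ and of $\xi\pt_\xi$ there commute and have
rational eigenvalues. The lemma follows.
\end{proof}

\subsection{From shifts to connections}
Let $A=\kk[[t,\tau]]$, with maximal ideal $\mathfrak m$. The three shifts act
on $A$ by Taylor's formula. We have $\s_n=\exp\pt_n$ and $\s_w=\exp\pt_w$, where
$$
\pt_n=\tau\pt_x,\qquad\pt_w=-\tau(x\pt_x+t\pt_t+\tau\pt_\tau).
$$
These two shifts act trivially on the associated graded ring.

Let $\cL$ be a free module of finite rank over $A$, or over $\kk[[\tau]]$, with
commuting semilinear automorphisms $\s_n$ and $\s_w$. The decomposition of
$\cL/\mathfrak m\cL$ by joint eigenvalues $(\lambda,\beta)$ lifts to $\cL$.
Indeed, one removes the off-diagonal blocks of $\s_n$ order by order, by
solving Sylvester equations, and then does the same for $\s_w$. The summand for
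$(\lambda,\beta)$ is the set on which $\lambda^{-1}\s_n-1$ and
$\beta^{-1}\s_w-1$ are topologically nilpotent, so it is canonical.

Taking determinants in $\s_n\s_w=\s_w\s_n$ on a summand gives
$\beta'/\beta=-x\lambda'/\lambda$. So $W=\log\beta+x\log\lambda$ satisfies
$\lambda=e^{W'}$ and $\beta=e^{W-xW'}$. On this summand, divide each shift $\s$
by $e^{\s(wW)-wW}\in\kk[[\tau]]$. The logarithms $\nabla_n$ and $\nabla_w$ of
the resulting operators then converge.

Modulo any power of $\mathfrak m$, the power $\s^j$ is a polynomial in $j$, and
its derivative at $0$ is $\log\s$. Hence $\nabla_n$ and $\nabla_w$ form a flat
connection over $\pt_n$ and $\pt_w$. The operator
$$
\nabla=\nabla_w+x\nabla_n
$$
is $\kk$-linear, and lies over the derivation $-\tau(t\pt_t+\tau\pt_\tau)$.

Call a finite dimensional $\kk((\tau))$-space with shifts $\s_n,\s_w$
\emph{tame} if it has an invariant lattice, and if on each summand $\nabla$ is
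regular with rational exponents. Tameness passes to direct sums and to
subquotients. It is not affected by changing the sign of $\s_n$.

\subsection{An invariant lattice}
Regard the system of Proposition \ref{prop.generic} as a semilinear action of
$\BZ^3$ on $(\operatorname{Frac}A)^r$. The next argument is of Ore--Sato type.

\begin{lemma}\label{lem.lattice}
There is a free $A$-lattice $\cL$ which is standard at the prime $(\tau)$ and
satisfies $\s_n\cL=\s_w\cL=\cL$, such that $\s_m\cL$ differs from $\cL$ only at
finitely many primes $(t-c\tau)$ with $c\in\BQ$.
\end{lemma}

\begin{proof}
Start with the standard lattice at each prime of height one. Each of the three
shifts respects these lattices, except at finitely many \emph{bad} primes. The
prime $(\tau)$ is not bad.

Any other prime is given by a Puiseux series $m=M(x,\tau)$ of valuation greater
than $-1$. If a shift fixes the prime, then a power of it fixes this equation.
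Shifts of $n$ and $w$ change $M$ by terms of positive valuation, so the shift
cannot move $m$. If the stabilizer has rank two, then $\pt_nM=\pt_wM=0$, and
the prime is $(t-c\tau)$ with $c\in\BC$.

Every other orbit is an abelian group of rank at least two. After its bad
primes are removed, its Cayley graph has exactly one infinite component, and
this component has finite complement. Transport the lattice from that component
to the whole orbit. The result is equivariant, and differs from the standard
choice at finitely many primes.

The primes $(t-c\tau)$ are fixed by $\s_n$ and $\s_w$. For irrational $c$ they
are not bad for $\s_m$. This follows from Proposition \ref{prop.generic}(a),
since $e(c\tau)$ and $e(\tau)$ are algebraically independent. By commutativity,
they are not bad for $\s_n$ or $\s_w$ either.

For rational $c$, replace the lattice at each bad prime by the transport, under
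a power of $\s_m$, of the lattice at a prime which is not bad. Finally, let
$\cL$ be the intersection of all the chosen lattices. It is reflexive, hence free.
\end{proof}

\subsection{The monodromy theorem}

\begin{proposition}\label{prop.tame}
For every $M\ge1$, the space $(\cL/t^M\cL)[1/\tau]$ is tame.
\end{proposition}

\begin{proof}
Choose $p=\prod_{i=1}^N(t-c_i\tau)$, with $c_i\in\BQ$, such that
$\xi=p\,\s_m^{-1}$ maps $\cL$ into $t^M\cL$. This operator commutes with
$\s_n$, and $\s_w^j\xi=(1+j\tau)^{-N}\xi\s_w^j$. So it preserves the summands
of $\cL$, and we may assume that there is only one. Differentiating in $j$
gives $[\nabla,\xi]=-N\tau\xi$.

Put $\zeta=\nabla+Nt$. On $\cL[1/\tau]$, with $w=1/\tau$ and $m=t/\tau$, the
only nonzero commutators among $\xi,\zeta,m,w$ are
$$
[m,\xi]=\xi,\qquad[\zeta,w]=1.
$$
Both $\xi$ and $\zeta$ are topologically nilpotent. We therefore treat them as
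coordinates, with $\xi\pt_\xi=m$ and $\pt_\zeta=-w$.

\emph{Step 1: $\cL$ is finite over $\kk[[\xi,\zeta]]$.}
By Lemma \ref{lem.lattice}, the module $\mathcal N=\cL/\xi\cL$ is killed by a
product of factors $t-c\tau$ with $c\in\BQ$. It has projective dimension one
over $A$, so it is free of finite rank over $\kk[[\tau]]$. On it, $\zeta$ is a
connection over $-\tau^2\pt_\tau$.

By the formal index theorem \cite{Ma}, each $\zeta^j\mathcal N$ is open in
$\mathcal N$. In particular, $\cL/(\xi,\zeta)\cL$ is finite dimensional. Since
$\cL$ is $(\xi,\zeta)$-adically separated, the claim follows.

\emph{Step 2: a regular connection.}
By Proposition \ref{prop.generic}(b), after extending scalars to
$\kk((t^{1/\mu}))[[\tau]]$, the module $\cL$ splits into summands of rank one.
So $\xi$ and $\zeta$ act semisimply on $\cL/\tau\cL$ at generic $t$. Their
eigenvalues trace out a curve with a reduced equation $f(\xi,\zeta)=0$, and $f$
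is not divisible by $\xi$.

We have $f\tau^j\cL\subset\tau^{j+1}\cL$ for all $j$. Hence $f\pt_\zeta$ and
$f\xi\pt_\xi$ preserve $\cL$. So $\cL[1/(\xi f)]$ is a flat connection which is
regular along each branch of $\xi f=0$. Its exponents along $\xi=0$ are
eigenvalues of $m$ on $\mathcal N[1/\tau]$, and these are rational.

\emph{Step 3: the exponents along $f=0$.}
They are eigenvalues of $(f/f_\zeta)\pt_\zeta$ on $\cL/f\cL$ at the generic
points of the curve. This operator kills $\tau\cL/f\cL$. So it suffices to
compute it modulo $\tau$, on each summand of rank one.

Passing from $(\s_m^{-1},\nabla)$ to $(\xi,\zeta)$ amounts to multiplying the
formal solution by $\tau^{-Nm}/\prod_i\Gamma(m+1-c_i)$. By Stirling's series,
the summand has a generator $v$ on which $\xi$ and $\zeta$ act as $\s_m^{-1}$
and $-\tau(t\pt_t+\tau\pt_\tau)$ act on an expression $e^{wV(t)}\tau^\kappa$,
with $\kappa\in\BQ$. Here we suppress $x$. For any Puiseux series $a(t)$ we
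have, modulo $\tau^2$,
$$
\xi^j(av)=e^{-jV'}\big(a-\tau ja'+\tfrac12\tau j^2V''a\big)v,\qquad
\zeta(av)=\big((V-tV')a-\tau ta'-\tau\kappa a\big)v.
$$
The first formula also defines the rational powers of $\xi$ modulo $\tau^2$.

The branch is $\zeta=h(\xi)$, where $h(e^{-V'})=V-tV'$. With $D=\xi\,d/d\xi$,
differentiation gives $Dh=t$ and $V''D^2h=-1$ at $\xi=e^{-V'}$. Therefore
$$
(\zeta-h(\xi))(av)=(\tfrac12-\kappa)\,\tau av\pmod{\tau^2}.
$$
So the residue $(\zeta-h(\xi))\pt_\zeta$ acts by the rational number $\kappa-3/2$.

\emph{Step 4: back to $\tau$.}
By Lemma \ref{lem.surface}, the connection $\mathcal N[1/\zeta]$ is regular
with rational exponents. For large $j$, the module $\zeta^j\mathcal N$ has no
$\zeta$-torsion. Also $w\zeta^j\mathcal N\subset\zeta^{j-j_0}\mathcal N$ for a
fixed $j_0$. So a sufficiently small $\zeta\pt_\zeta$-stable lattice of
$\mathcal N[1/\zeta]$ can be regarded as an open subspace
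$\Lambda\subset\mathcal N$ which is stable under $w\zeta$.

The $\kk[[\tau]]$-span of $\Lambda$ is a lattice stable under $w\zeta$, and
$w\zeta$ lies over $-\tau\pt_\tau$. Hence $\mathcal N[1/\tau]$ is regular. Each
of its exponents is, up to sign and an integer, an eigenvalue of $w\zeta$ on
$\Lambda$, and is therefore rational.

Finally, $(\cL/t^M\cL)[1/\tau]$ is a quotient of $\mathcal N[1/\tau]$. On it,
$w\nabla$ differs from $w\zeta$ by $Nm$, which is nilpotent and commutes with
$w\zeta$. The proposition follows.
\end{proof}

\subsection{End of the proof}
Let $\mathcal R_0$ be the ring of germs of holomorphic functions of $(x,\tau)$
along $|x|\le R$, $\tau=0$, and let $\mathcal K$ be its fraction field. This
ring acts on germs of functions of $(n,w)$, meromorphic in $w$, which are
defined for large $n$ and for $x$ near that disk. Tensor this module with
$\mathcal K$, and let $\mathcal V$ be the span of all the shifts of $J$ in the
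result. The class of $J$ is nonzero, since $J(n,\cdot)$ vanishes on no open set.

Consider a system from Proposition \ref{prop.generic}, and let $\Lambda$ be its
lattice at the prime $(t)$ from Lemma \ref{lem.lattice}. By construction,
$\Lambda$ is defined over the field of convergent germs. Send the basis vectors
to the functions $\Sigma(Z^{\nu_i})$, and take the constant term at $m=0$. This
map is $\mathcal K$-linear and commutes with $\s_n$ and $\s_w$.

The poles at $m=0$ have bounded order. So for large $M$ the map kills
$m^M\Lambda$, and the constant term of $F$ lies in the image of
$m^{-M}\Lambda/m^M\Lambda\cong\Lambda/t^{2M}\Lambda$. By Lemma
\ref{lem.recover} and Proposition \ref{prop.tame}, the space $\mathcal V$ is
finite dimensional, and $\mathcal V\otimes\kk((\tau))$ is tame.

Let $Y$ be a basis of $\mathcal V$ which consists of shifts of $J$ and starts
with $J$. A nonzero element of $\mathcal R_0$ is a power of $\tau$ times a unit
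near $(x_0,0)$, for all but finitely many $x_0$. This gives (a). A formal
solution defines a map on $\mathcal V$ which commutes with the shifts, and this
gives (c).

For (b), we must see that one finite set carries the singularities of all the
coefficients. Let $\mathcal A\subset\kk$ be the ring of meromorphic functions
on a finite branched cover of the disk, with poles allowed over a finite set
which contains the branch points. We enlarge $\mathcal A$ finitely many times.
Any lattice has a basis defined over some $\mathcal A((\tau))$, because the
matrix of base change can be truncated.

Apply this to an invariant lattice. Adjoin the eigenvalues $\lambda,\beta$, and
invert them and their nonzero differences. This gives (d). The splitting and
the logarithms $\nabla_n,\nabla_w$ are now defined over $\mathcal A[[\tau]]$.

In each summand choose a lattice on which $\nabla_{\tau\pt_\tau}$ has a residue
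with eigenvalues in $\BQ\cap[0,1)$, and truncate again. The matrix of
$\nabla_{\pt_x}$ has no pole in $\tau$. Indeed, by flatness, its leading polar
coefficient would be an eigenvector, with nonzero integer eigenvalue, for the
adjoint action of the residue.

On a disk $U_0$ which avoids the finite set, solve the equation in $x$ order by
order in $\tau$. What remains is a regular singular equation over
$\BC((\tau))$ with rational exponents. This gives (b). \qed

\begin{remark}\label{rem.S}
The eigenvalues $\lambda$ and $\beta$ are the limits, as $t\to0$, of
$\exp(\pt_xW_c)$ and $\exp(W_c-x\pt_xW_c-t\pt_tW_c)$. Also $t\pt_tW_c\to0$,
since $\exp(\pt_tW_c)$ is a Puiseux series. The signs that we dropped
contribute multiples of $\pi i\a$. So in Theorem \ref{thm.1},
$$
S_j(\a)\equiv2\pi i\lim_{t\to0}W_c(\a/2\pi i,t)\pmod{\pi i\a\BZ+4\pi^2\BZ},
$$
where $W_c$ is a critical value of \eqref{eq.pot}, after subtraction of a
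linear form in $u$ with coefficients in $2\pi i\BZ$.
\end{remark}

\section{Proof of Theorem \ref{thm.2}}

\subsection{Two estimates for the loop expansion}

\begin{lemma}\label{lem.gevrey}
There is a disk $D_0$ around $0$ on which, for all $n\ge1$ and $N\ge0$,
$$
|R_N(\a)|\le C^{N+1}N!,\qquad
\Big|J_{K,n}(e^{\a/n})-\sum_{j<N}R_j(\a)(\a/n)^j\Big|\le C^{N+1}N!\,n^{-N}.
$$
\end{lemma}

\begin{proof}
For small $\e$, the bounds on $C_{K,k}$ give $|h_k(\a,y)|\le2^{-k}$ when
$k\ge1$, $|\a|\le\e$ and $|y|\le\e/k$. So the coefficient of $y^j$ in $h_k$ is
at most $2^{-k}(k/\e)^j$ in modulus. By \eqref{eq.cyc}, the sum of these
coefficients over $k$ is $R_j(\a)$.

Let $|\a|\le\e/2$. Then $h_k(\a,\a/n)$ differs from its Taylor polynomial of
degree $N-1$ by at most $2^{1-k}(k/n)^N$. For $k\le n$ this follows by bounding
the tail of the series. For $k>n$ it follows by bounding the polynomial, since
$h_k(\a,\a/n)=0$. Now use $\sum_k2^{-k}k^N\le C^{N+1}N!$.
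\end{proof}

\begin{lemma}\label{lem.P}
On every compact subset of $\BC$ we have $|P_{K,k}(e^\a)|\le C^{k+1}k!$.
\end{lemma}

\begin{proof}
Put $X=e^\a$. By \eqref{eq.rec}, the nonzero operator
$\sum_iA_i(X,e^h)e^{ihX\pt_X}$ kills $\sum_kR_kh^k$. Expanding in $h$ gives
$\sum_{j=0}^k\mathcal D_jR_{k-j}=0$, with $\mathcal D_0\ne0$. The
$\mathcal D_j$ are polynomials in $X$ and $X\pt_X$, of bounded degree in $X$.

The operator $\mathcal D_0$ does not lower the degree at $X=\infty$ of a
rational function, unless that degree is a root of its indicial polynomial.
Hence $\deg R_k\le\max(C,\,C+\max_{j<k}\deg R_j)$. The same argument at $X=0$
bounds the order of the pole. So the exponents of $P_{K,k}$ are $O(k+1)$, and
the Bernstein--Walsh inequality extends the bound of Lemma \ref{lem.gevrey}
from $D_0$ to any compact set.
\end{proof}

\subsection{Propagation from small angles}
Let $N=\lfloor\eta n\rfloor$ with $0<\eta<1$, and consider the entire function
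$$
G_n(\a)=\D_K(e^\a)^{2N}\Big(J_{K,n}(e^{\a/n})-\sum_{k<N}R_k(\a)(\a/n)^k\Big).
$$
Let $B\subset\Omega_K$ be compact and free of zeros of $\D_K(e^\a)$. After
shrinking $D_0$, choose a domain $\Omega'\Subset\Omega_K$ which contains $B$
and $\overline D_0$. The constants below are independent of $\eta$, provided
that $n$ is large in terms of $\eta$.

By \eqref{eq.apriori} and Hartogs' lemma, $|J_{K,n}(e^{\a/n})|\le e^N$ on
$\Omega'$. So Lemma \ref{lem.P} gives $|G_n|\le C^N$ on $\Omega'$, while
Lemma \ref{lem.gevrey} gives $|G_n|\le(C\eta)^N$ on $D_0$. By the two-constants
theorem there is $\theta>0$, independent of $\eta$, such that
$$
\Big|J_{K,n}(e^{\a/n})-\sum_{k<N}R_k(\a)(\a/n)^k\Big|\le(C\eta^\theta)^N
\quad\text{on }B.
$$
For small $\eta$ this is exponentially small. By Lemma \ref{lem.P}, the terms
with $k_1\le k<N$ then add up to $O(n^{-k_1})$, for each fixed $k_1$. This
proves \eqref{eq.loop} on $B$.

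In particular, $J_{K,n}(e^{\a/n})$ converges to $1/\D_K(e^\a)$ uniformly on a
small circle around any point of $\Omega_K$. By the maximum principle, the
limit extends holomorphically inside the circle. So $\D_K(e^\a)$ has no zero in
$\Omega_K$, and (a) is proved.

For (b), put $u=\max_j\Re(S_j/\a)$ on $U$. By \eqref{eq.main},
$$
\limsup_n\tfrac1n\log|J_{K,n}(e^{\a/n})|\le u(\a).
$$
Outside a discrete subset of $U$, the numbers $e^{S_j(\a)/\a}$ are distinct and
none of the series in \eqref{eq.main} vanishes at $\a$. Equality holds at such
points, because a nontrivial combination of the $n$th powers of distinct
numbers of modulus one does not tend to $0$.

Thus $u\le0$ on $\Omega_K\cap U$, while $u$ takes positive values arbitrarily
near each boundary point of $\Omega_K$ in $U$. At such a point, some
nonconstant function $\Re(S_j/\a)$ vanishes. \qed

\end{document}
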